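\documentclass[12pt]{amsart}
\usepackage{latexsym, amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\def\p{\partial}
\def\R{\mathbb R}
\def\HH{\mathbb H}
\def\Z{\mathbb Z}
\def\A{\mathcal A}
\def\U{\mathcal U}
\def\Y{\mathcal Y}
\def\N{\mathcal N}
\def\sl{\mathfrak s}
\def\eps{\epsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}

\begin{document}

\title[Constant mean curvature in asymptotically hyperbolic manifolds]
{Closed hypersurfaces of constant mean curvature in asymptotically hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an asymptotically hyperbolic manifold of dimension $3\le n\le 7$ with the usual fall-off contains a closed, almost embedded hypersurface of constant mean curvature $c$ for every $c>n-1$. No sign condition is imposed on the scalar curvature. The same holds for Poincar\'e--Einstein manifolds with arbitrary conformal infinity. Such a result was known in dimension three when the scalar curvature is at least $-6$.
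\end{abstract}

\maketitle

\section{Introduction}

Hypersurfaces of constant mean curvature are the critical points of the isoperimetric problem. In a noncompact manifold, the main obstacle to finding them is that approximate solutions can escape to infinity. Building on work of Brendle and Chodosh \cite{BC}, Shi \cite{Sh} used the Hawking mass to show that a non-flat asymptotically flat three-manifold with nonnegative scalar curvature has regions of every volume with less area than the Euclidean ball. This prevents the escape. It yields isoperimetric regions of all volumes \cite{CCE}, and Mazurowski and Zhu \cite{MZ} used it to find closed surfaces of any prescribed constant mean curvature in these manifolds, in response to a conjecture of Zhou \cite{Zh}. Shi expected a similar picture in the hyperbolic setting, and it is also proved in \cite{MZ} that an asymptotically hyperbolic three-manifold with scalar curvature at least $-6$ contains a compact surface of constant mean curvature $c$ for every $c>2$. The curvature bound and the dimension both enter through the monotonicity of the Hawking mass. In this paper we show that, for asymptotically hyperbolic manifolds without boundary, the existence theorem needs neither. We begin with two definitions.

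\begin{defi}\label{defah}
A complete connected manifold $(M^n,g)$ without boundary is {\rm asymptotically hyperbolic} (AH) if the complement of a compact set is diffeomorphic to $N\times(r_0,\infty)$, where $(N,g_N)$ is a nonempty closed manifold, and, with $b=dr^2+e^{2r}g_N$,
$$
|g-b|_b+|\nabla_b\, g|_b+|\nabla_b^2\, g|_b\to0\qquad\text{as }r\to\infty.
$$
\end{defi}

The manifold $N$ may be disconnected. We measure the deviation of the curvature from that of $\HH^n$ by
$$
\mathcal S=R_g+n(n-1),\qquad \mathcal E=\Ric+(n-1)g,\qquad \mathcal R=\Rm-\Rm_{-1},
$$
where $\Rm_{-1}$ is the tensor of constant curvature $-1$ formed with $g$. We write $\mathcal S^-=\max\{-\mathcal S,0\}$.

\begin{defi}\label{defc}
An open set $\Omega$ has {\rm almost embedded boundary} if each point of $\p\Omega$ has a chart in which $\p\Omega$ is a union of smooth graphs $w_1\le\dots\le w_l$, consecutive graphs agree only on a null set, and $\Omega$ consists of every other one of the regions that the graphs cut out. It is a {\rm $c$-domain} if each graph has mean curvature $c$ with respect to the normal pointing out of $\Omega$.
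\end{defi}

This is the regularity obtained by Zhou and Zhu \cite{ZZ} in closed manifolds. The boundary of a bounded $c$-domain is a closed immersed hypersurface which may touch itself but does not cross itself. Our main result is the following.

\begin{theo}\label{main}
Let $(M^n,g)$ be an AH manifold, $3\le n\le7$, which satisfies one of the following conditions:
\begin{enumerate}
\item[(i)] $|\mathcal R|=O(e^{-\tau r})$ for some $\tau>\frac{n-1}2$, and $\mathcal S^-$ is integrable;
\item[(ii)] $\Ric=-(n-1)g$ outside a compact set;
\item[(iii)] $|\mathcal R|=O(e^{-r})$, $\mathcal S^-=o(e^{-r})$ and $H_1(N;\Z_2)\ne0$.
\end{enumerate}
Then for every $c>n-1$, $M$ contains a nonempty bounded $c$-domain. In particular, it contains a closed, almost embedded hypersurface of constant mean curvature $c$.
\end{theo}

The range of $c$ is optimal, as $\HH^n$ shows. Condition (i) holds under the usual hypotheses for the definition of the mass \cite{Wa}, \cite{CH}, whatever the sign of the mass or of $\mathcal S$. When $\tau>n-1$ the integrability is automatic. Condition (ii) covers Poincar\'e--Einstein manifolds, and the bound on $\mathcal R$ in (iii) holds for smoothly conformally compact AH metrics. Apart from \cite{MZ}, the existence results we know of in this setting are perturbative. They give large spheres, with $c$ close to $n-1$ \cite{Ri}, \cite{NT}, or small ones, with $c$ large \cite{Ye}.

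The three cases come from one statement: the fall-off has to be checked only along a single cycle at infinity, and a cycle of lower dimension needs less of it.

\begin{theo}\label{general}
Let $(M^n,g)$ be an AH manifold, $3\le n\le7$. Let $\Gamma\subset N$ be a closed connected submanifold of dimension $j\ge1$ with $[\Gamma]\ne0$ in $H_j(N;\Z_2)$. Suppose that for each $\ell>0$ the $\ell$-neighborhood $T_\rho$ of $\Gamma\times\{\rho\}$ satisfies
\begin{equation}\label{falloff}
\int_{T_\rho}\mathcal S^-+e^{j\rho}\sup_{T_\rho}|\mathcal E|\,\sup_{T_\rho}|\mathcal R|\to0\qquad\text{as }\rho\to\infty .
\end{equation}
Then $M$ contains a nonempty bounded $c$-domain for every $c>n-1$.
\end{theo}

A $c$-domain is a critical point of $\A(\Omega)=|\p\Omega|-c|\Omega|$. Let $\omega$ be the value of $\A$ at the ball of mean curvature $c$ in $\HH^n$. The method of \cite{Maz}, \cite{MZ} requires a mountain pass value strictly below $\omega$, and the isoperimetric inequality supplies it. We allow the escape to infinity and study its topology, following the barycenter argument of Bahri and Coron \cite{BaC} for the critical Sobolev exponent. If there is no $c$-domain, the only critical configurations consist of $k$ balls at infinity. This forces the family of unions of $k$ balls centered along $\Gamma$ to be homologically nontrivial for all $k$. But a large number of such balls must overlap, and overlapping lowers $\A$. For earlier work on escape to infinity in Euclidean space see \cite{CM}, \cite{Maz}, \cite{St}. Mazurowski and Zhou have also announced many-parameter arguments for radially increasing prescribed mean curvature there.

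Two analytic results are needed, and both hold on every AH manifold. The first is an area bound for almost critical sequences (Lemma \ref{bounded}). In flat ends such a bound comes from dilations, which $\HH^n$ does not have. We show instead that a sequence of unbounded area would somewhere converge to a horosphere, whose mean curvature is not $c$. The second is a deformation lemma (Lemma \ref{deform}). It uses the almost minimizing property and the combinatorial argument of Pitts \cite{Pi}, in the form adapted to $\A$ in \cite{ZZ}. We prove the regularity of limits by a penalization, similar in spirit to the selection principle of \cite{CL}, which avoids the gluing of replacements. We do not know whether \eqref{falloff} can be dropped, or whether the hypersurface can always be taken embedded.

The paper is arranged as follows. Section 2 fixes the variational setting and recalls some facts on stable hypersurfaces. Section 3 contains the proofs of the theorems.

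\section{Preliminary}

Throughout, $(M^n,g)$ is AH, $3\le n\le7$, and $c>n-1$ is fixed. We extend $r$ smoothly to $M$. Homology and cohomology have coefficients in $\Z_2$.

Let $p_i\in M$. Along a subsequence, either $p_i$ is bounded, and we put $M_\infty=M$, or $r(p_i)\to\infty$. In the second case take normal coordinates $x$ of $N$ at the projection of $p_i$. In the coordinates $y=e^{r(p_i)}x$, $t=r-r(p_i)$, the metrics converge in $C^2_{loc}$ to $dt^2+e^{2t}|dy|^2$, and we put $M_\infty=\HH^n$. In both cases we call $M_\infty$ the \emph{limit along $p_i$} and regard functions on $M$ as functions on larger and larger subsets of $M_\infty$.

It follows that $M$ has bounded curvature and positive injectivity radius. For fixed $s$ and $r(p)\to\infty$, the exponential map identifies $B(p,s)$ with a hyperbolic ball by a $(1+o(1))$-bi-Lipschitz map. Also $\nabla^3r$ is bounded and
\begin{equation}\label{hessr}
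|\nabla r|=1+o(1),\qquad \nabla^2r=g-dr^2+o(1).
\end{equation}
We fix $\iota>0$ so small that balls of radius at most $2\iota$ are convex and uniformly bi-Lipschitz to Euclidean balls.

Let $\alpha(s)=|\p B_s|-c|B_s|$ for the ball $B_s\subset\HH^n$. Since $\alpha'=((n-1)\coth s-c)|\p B_s|$, the function $\alpha$ increases to a nondegenerate maximum $\omega>0$ at the radius $s_0$ with $(n-1)\coth s_0=c$, and then decreases to $-\infty$. We fix $s_1>s_0$ with $\alpha(s_1)=-4\omega$.

It is convenient to work with functions that are close to characteristic functions. For $u\in BV(M;[0,1])$ let $P(u;U)=|Du|(U)$, $P(u)=P(u;M)$, and
$$
\A(u)=P(u)-c\int_Mu,\qquad Q(u)=\int_Mu(1-u).
$$
Sets are identified with their characteristic functions. The functional $\A$ is convex, and $Q$ is $1$-Lipschitz for the $L^1$ norm $\|\cdot\|_1$. Let $\U=W^{1,1}(M;[0,1])$ with the norm topology. The sets
$$
W^a_\delta=\{u\in\U:\ \A(u)<a,\ Q(u)<\delta\}
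$$
are open in $\U$.

By \emph{smoothing} we mean the map $u\mapsto\sum\zeta_\mu\,(u*\varrho_t)$, formed with a partition of unity and mollifiers in charts. On functions with support in a fixed compact set it is continuous from $L^1$ to $\U$. On such functions with bounded $P$, it moves $u$ by $o(1)$ in $L^1$ and raises $\A$ by at most $o(1)$, uniformly as $t\to0$.

Let $\bar u(p)$ be the average of $u$ over $B(p,\iota)$. Then $\bar u$ is uniformly Lipschitz, and $\int\bar u$ is comparable to $\int u$.

\begin{lemm}\label{iso}
For $u\in BV(M;[0,1])$ and all small $\theta>0$,
\begin{equation}\label{iso1}
\int_Mu\le C(1+P(u)),\qquad \int_{\{\bar u\le\theta\}}\bar u\le C\theta^{1/n}P(u)+CQ(u).
\end{equation}
\end{lemm}

\begin{proof}
By \eqref{hessr}, $\Delta r\ge1$ outside a compact set, and $\int u\Delta r\le CP(u)$. This gives the first inequality. Let $B=B(p,\iota)$ with $\bar u(p)\le\theta$, and let $E_t=\{u>t\}$. Then $\int_Bu\le2\int_Bu(1-u)+|B\cap E_{1/2}|$. For $\frac14<t<\frac12$ we have $|B\cap E_t|\le4\theta|B|$, so the relative isoperimetric inequality gives $|B\cap E_t|\le C\theta^{1/n}P(E_t;B)$. Integrate in $t$ and then in $p$.
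\end{proof}

Let $\Y$ be the convex set of smooth vector fields with $|Y|+|\nabla Y|+|\nabla^2Y|\le1$. If $\phi_t$ is the flow of $Y$ and $u_t=u\circ\phi_{-t}$, then $\frac d{dt}\A(u_t)=\A'(u_t)Y$, where
$$
\A'(u)Y=\int G_Y(Du)-c\int u\dv Y,\qquad
G_Y(\xi)=|\xi|\dv Y-\frac{\langle\nabla_\xi Y,\xi\rangle}{|\xi|}.
$$
For $Y,Y'\in\Y$ and $|t|\le1$, a change of variables and \eqref{iso1} give $Q(u_t)\le CQ(u)$ and
\begin{equation}\label{flow}
\begin{split}
\|u_t-u\|_1&+|P(u_t)-P(u)|\\
&+|\A'(u_t)Y'-\A'(u)Y'|\le C|t|(1+P(u)).
\end{split}
\end{equation}
If the fields are supported in a bounded set $U$, then $P(u)$ may be replaced by $P(u;U)$ on the right. The \emph{slope}
$$
\sl(u)=\sup_{Y\in\Y}\frac{|\A'(u)Y|}{1+P(u)}
$$
is bounded and continuous on $\U$, and $|\sl(u_t)-\sl(u)|\le C|t|$.

We use two theorems on stable minimal hypersurfaces of $\R^n$, $n\le7$. A connected, properly embedded one with Euclidean area growth is a hyperplane \cite{SS}. A stable minimal cone that is smooth away from its vertex is a hyperplane \cite{Sim}. They apply to hypersurfaces $\Sigma\subset U$ whose second fundamental form $A$ satisfies
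\begin{equation}\label{stable}
\int_\Sigma|A|^2\varphi^2\le\int_\Sigma|\nabla^\Sigma\varphi|^2+C_0\varphi^2\qquad\text{for all }\varphi\in C^1_c(U).
\end{equation}
The next two lemmas are standard; compare \cite{ZZ}.

\begin{lemm}\label{compact}
Let $g_i$ be metrics converging in $C^2$ on an open set $U$. Let $\Sigma_i$ be almost embedded boundaries in $U$ with bounded area, which satisfy \eqref{stable} with a fixed $C_0$. Suppose that their mean curvatures are the restrictions of functions bounded in $C^1(U)$. Then a subsequence converges locally in $C^2$, as finite unions of ordered graphs.
\end{lemm}

\begin{proof}
By Schauder estimates it suffices to bound $|A|$ locally. If this fails, rescale at points where $|A|$ times the distance to the boundary of a fixed ball is maximal. The monotonicity formula bounds the area ratios, so the rescaled hypersurfaces converge in $C^2_{loc}$ to a minimal hypersurface in $\R^n$ with Euclidean area growth and $|A|(0)=1$. By the strong maximum principle its ordered sheets are equal or disjoint, so it is properly embedded, with multiplicity. It is stable by \eqref{stable}. This contradicts \cite{SS}.
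\end{proof}

\begin{lemm}\label{removable}
Let $B$ be a ball with center $p$ in a smooth manifold. Let $\Omega$ be a $c$-domain in $U=B\setminus\{p\}$ whose boundary $\Sigma$ has finite area and satisfies \eqref{stable}. Then $\Omega$ is a $c$-domain in $B$, up to the point $p$.
\end{lemm}

\begin{proof}
Let $d$ be the distance to $p$. The vector fields used to prove the monotonicity formula at $p$ are $O(d)$, so cutting them off on $B(p,s)$ causes an error $O(|\Sigma\cap B(p,2s)|)=o(1)$. Hence that formula holds, and $|\Sigma\cap B(p,s)|\le Cs^{n-1}$. As $n\ge3$, another cutoff shows that $\Sigma$ has bounded generalized mean curvature in $B$.

By Lemma \ref{compact}, every blow-up at $p$ converges in $C^2_{loc}(\R^n\setminus\{0\})$ to a smooth embedded stable minimal cone. By \cite{Sim} this is a hyperplane, with multiplicity $l$ equal to the density at $p$. So in each small annulus around $p$, $\Sigma$ consists of $l$ ordered graphs. They join to $l$ embedded sheets in a punctured ball, each of density one at $p$. By Allard's theorem \cite{Si} and elliptic regularity, each sheet extends smoothly across $p$. The extended sheets are still ordered.
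\end{proof}

Finally, we need Alexandrov's theorem in a form that allows touching. A bounded set of finite perimeter in $\HH^n$ with constant distributional mean curvature is a finite union of balls with disjoint interiors \cite{MS}; see also \cite{Al}. Thus
\begin{equation}\label{alex}
\text{a bounded $c$-domain in $\HH^n$ is a union of disjoint balls of radius $s_0$.}
\end{equation}

\section{Proof of the main theorems}

We first describe the limits of almost critical sequences and deduce a deformation lemma. We then estimate $\A$ on unions of balls. The topological argument comes last.

\begin{defi}\label{defdef}
A function $u\in\U$ is {\rm $(\eps,\delta)$-deformable} in a bounded open set $U$ if there are $u=v_0,v_1,\dots,v_l\in BV(M;[0,1])$, equal to $u$ outside a compact subset of $U$, such that
$$
\|v_\nu-v_{\nu-1}\|_1<\delta,\qquad Q(v_\nu)<\delta,\qquad\A(v_\nu)<\A(u)+\delta
$$
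for all $\nu$, and $\A(v_l)<\A(u)-\eps$.
\end{defi}

The inequalities are strict, so we may smooth the $v_\nu$ inside $U$ and interpolate linearly. As $\A$ is convex, this gives a continuous path $u^t\in\U$, $0\le t\le1$, with $u^0=u$ and $u^t=u$ outside $U$, such that
\begin{equation}\label{path}
Q(u^t)<2\delta,\qquad\A(u^t)<\A(u)+\delta,\qquad\A(u^1)<\A(u)-\eps.
\end{equation}

Fix $m\in\mathbb N$ and $0<r_*<\iota$. An \emph{admissible family} consists of $m$ concentric annuli $\{t_\mu<d(p,\cdot)<t'_\mu\}$ with $t_\mu>0$, $t_1'<r_*$ and $t'_{\mu+1}<t_\mu/4$. A sequence $u_i\in\U$ is \emph{critical at level $a$} if there are $\eps_i,\delta_i\to0$ such that
\begin{enumerate}
\item[(C1)] $\A(u_i)\to a$, $\sl(u_i)\to0$ and $Q(u_i)\le\delta_i^4$;
\item[(C2)] every admissible family contains an annulus in which $u_i$ is not $(\eps_i,\delta_i)$-deformable.
\end{enumerate}

\begin{lemm}\label{local}
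Let $u_i$ be a critical sequence, $M_\infty$ the limit along some points $p_i$, and $U_0\subset M_\infty$ a bounded open set with $P(u_i;U_0)\le\Lambda$. Along a subsequence, $u_i\to\chi_\Omega$ in $L^1_{loc}(U_0)$, and:
\begin{enumerate}
\item[(a)] $\Omega$ is a $c$-domain in $U_0$;
\item[(b)] if $\A'(u_i)Y\to0$ for all $Y\in C^\infty_c(U_0)$, then $|Du_i|\to|D\chi_\Omega|$ weakly in $U_0$.
\end{enumerate}
\end{lemm}

\begin{proof}
Pass to a subsequence along which $u_i$ and the measures $|Du_i|$ converge. The limit of $u_i$ is a characteristic function because $Q(u_i)\to0$.

Let $p\in U_0$. There is $r_p>0$ such that, for each annulus $U$ centered at $p$ with outer radius less than $r_p$, $u_i$ is not $(\eps_i,\delta_i)$-deformable in $U$ for infinitely many $i$. Otherwise we could choose $m$ widely separated annuli around $p$ in all of which $u_i$ is deformable for large $i$. After a slight enlargement they would form an admissible family, contrary to (C2). Fix such a $U$ and the corresponding subsequence. Let $U'\Subset U$ be a smaller annulus, and let $\zeta\in C_c^\infty(U;[0,1])$ equal $1$ near $\overline{U'}$. For a set $F$ put $v_F=\zeta\chi_F+(1-\zeta)u_i$.

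\emph{Step 1. A level set.} Let $E_t=\{u_i>t\}$. We have $\int_0^1|\chi_{E_t}-u_i|\,dt=2u_i(1-u_i)$, so the co-area formula and (C1) give
$$
\int_0^1\big(\A(v_{E_t})+\delta_i^{-2}\|\chi_{E_t}-u_i\|_1\big)\,dt\le\A(u_i)+C\delta_i^2 .
$$
Since $\A(v_{E_t})\ge\A(u_i)-\Lambda-c|U|$, some level set $E$ satisfies
\begin{equation}\label{level}
\A(v_E)\le\A(u_i)+C\delta_i^2,\qquad\|\chi_E-u_i\|_1\le C\delta_i^2 .
\end{equation}

\emph{Step 2. A penalized minimizer.} Choose $\varphi_\mu\in C_c^\infty(U_0)$, $\mu\ge1$, with $\|\varphi_\mu\|_{C^\mu}\le1$ and with span dense in $L^2(U_0)$. For sets $F$ with $F\triangle E\subset\overline{U'}$ put
$$
a_\mu(F)=\int\varphi_\mu(\chi_F-\chi_E),\qquad J(F)=\A(v_F)+\sum_\mu2^{-\mu}a_\mu(F)^2 .
$$
Let $\mathcal F$ be the family of such sets that can be reached from $E$ by a finite chain of such sets, along which $J\le J(E)$ and consecutive sets differ by volume less than $\delta_i$. A minimizing sequence for $J$ in $\mathcal F$ has an $L^1$ limit $F_i$. By lower semicontinuity $F_i\in\mathcal F$, and it is a minimizer. It also minimizes $J$ among all competitors with $|F\triangle F_i|<\delta_i$, since a better one would belong to $\mathcal F$.

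Along any of these chains $\A(v_F)\le\A(v_E)$ and $Q(v_F)\le Q(v_E)\le C\delta_i^2$. For large $i$, the chain from $u_i$ through $v_E$ to $v_i:=v_{F_i}$ therefore satisfies the first three inequalities of Definition \ref{defdef}. Hence $\A(v_i)\ge\A(u_i)-\eps_i$, and so
$$
\sum_\mu2^{-\mu}a_\mu(F_i)^2\le\eps_i+C\delta_i^2\to0.
$$
Also $P(v_i;U)\le\Lambda+c|U|+1$. It follows that $v_i\to\chi_\Omega$ in $L^1_{loc}(U_0)$.

Moreover,
\begin{equation}\label{vstat}
\A'(v_i)Y\to0\qquad\text{for all }Y\in C_c^\infty(U).
\end{equation}
Otherwise, by \eqref{flow}, flowing by $Y$ or $-Y$ for a fixed short time would decrease $\A$ monotonically, and by a fixed amount. This would prolong the chain to an $(\eps_i,\delta_i)$-deformation.

\emph{Step 3. Proof of (a).} The penalty is Lipschitz in $L^1$, so $F_i$ minimizes perimeter in small balls of $U'$ up to a multiple of the volume changed. As $n\le7$, $\Sigma_i=\p F_i\cap U'$ is an embedded $C^{1,\gamma}$ hypersurface \cite{Mag}. By the first variation of $J$, its mean curvature is the restriction of the smooth function
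$$
h_i=c-2\sum_\mu2^{-\mu}a_\mu(F_i)\varphi_\mu .
$$
So $\Sigma_i$ is smooth, and $h_i\to c$ in $C^1$. The second variation of $J$ gives
$$
\int_{\Sigma_i}\big(|A|^2+\Ric(\nu,\nu)+\p_\nu h_i\big)\varphi^2\le\int_{\Sigma_i}|\nabla\varphi|^2+2\sum_\mu2^{-\mu}\Big(\int_{\Sigma_i}\varphi_\mu\varphi\Big)^2 .
$$
The last term is at most $2|\Sigma_i|\int_{\Sigma_i}\varphi^2$. Hence \eqref{stable} holds, for large $i$, with $C_0$ independent of $i$, $U$ and $U'$.

By Lemma \ref{compact}, $\Sigma_i$ converges as a union of ordered graphs. Consecutive graphs have opposite outward normals, so their limits have opposite nonzero mean curvature vectors. The limits can therefore agree only on a null set. Thus $\Omega$ is a $c$-domain in $U'$, its boundary satisfies \eqref{stable}, and
\begin{equation}\label{strict}
\int G(Dv_i)\to\int G(D\chi_\Omega)
\end{equation}
for every continuous integrand $G(x,\xi)$ that is $1$-homogeneous in $\xi$ and supported in $U'$. As $U$ and $U'$ are arbitrary, Lemma \ref{removable} shows that $\Omega$ is a $c$-domain near $p$.

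\emph{Step 4. Proof of (b).} Let $d$ be the distance to $p$. For small $s$ take $U=\{s<d<6s\}$ and $U'=\{2s<d<5s\}$. Let $Y$ be supported in $\{d<4s\}$ and equal to $d\,\nabla d$ on $\{d\le3s\}$. It is the sum of a field supported in $U$ and a field supported where $v_i=u_i$. By \eqref{vstat} and the hypothesis, $\A'(v_i)Y\to0$. By (a), $\A'(\chi_\Omega)Y=0$. Hence $\int G_Y(Dv_i)\to\int G_Y(D\chi_\Omega)$.

Choose a cutoff $\psi\ge0$ supported in $\{d<3s\}$ and equal to $1$ near $\{d\le2s\}$. Applying \eqref{strict} to $(1-\psi)G_Y$, we obtain
$$
\int\psi\,G_Y(Dv_i)\to\int\psi\,G_Y(D\chi_\Omega).
$$
On $\{d\le3s\}$ we have $\nabla Y=\mathrm{Id}+O(s^2)$. So $G_Y(\xi)-|\xi|$ is a small perturbation of $(n-2)|\xi|$, and is nonnegative and convex in $\xi$. Its integral is lower semicontinuous \cite[Theorem 2.38]{AFP}. Therefore $\limsup\int\psi|Dv_i|\le\int\psi|D\chi_\Omega|$. Any weak limit of $|Dv_i|$ is at least $|D\chi_\Omega|$, so the two agree where $\psi>0$. Since $v_i=u_i$ on $\{d<s\}$, this proves (b) near $p$.
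\end{proof}

A bound on $\A$ does not by itself bound the area. The next lemma supplies this bound. Part (a) above, which assumes no stationarity, is what makes it possible.

\begin{lemm}\label{bounded}
If $u_i$ is a critical sequence, then $P(u_i)$ is bounded.
\end{lemm}

\begin{proof}
Suppose that $P_i=P(u_i)\to\infty$. Then $c\int u_i=P_i+O(1)$. Where $\nabla u_i\ne0$, put
$$
\vartheta_i=\min\big\{1,\ |\nabla r\wedge\nabla u_i|^2/|\nabla u_i|^2\big\}.
$$
Given $\theta>0$, let $Y=\psi(r)\nabla r$, where $\psi$ increases from $0$ to $1$ on an interval far out and $\psi'\le\theta$. By \eqref{hessr},
$$
G_Y(\nabla u_i)\le\big(\psi(n-1-\vartheta_i)+2\theta\big)|\nabla u_i|\le(n-1-\vartheta_i+2\theta)|\nabla u_i|,
$$
and $\dv Y\ge n-1-\theta$ outside a compact set. Since $\A'(u_i)Y=o(P_i)$, we get $\int\vartheta_i|\nabla u_i|\le3\theta P_i+o(P_i)$. As $\theta$ is arbitrary,
\begin{equation}\label{tilt}
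\int\vartheta_i|\nabla u_i|=o(P_i).
\end{equation}

Next we find many balls that meet both phases. The integral $\int\bar u_i$ is comparable to $P_i$. By the second inequality in \eqref{iso1}, there is a fixed $\theta\in(0,\frac12)$ with $|\{\bar u_i>\theta\}|\ge P_i/C$. Let $f_i$ be the piecewise linear function of $\bar u_i$ which is $0$ for $\bar u_i\le\theta/2$ and $1$ for $\bar u_i\ge\theta$. Its gradient is uniformly bounded and vanishes outside $Z_i=\{\theta/2\le\bar u_i\le\theta\}$. The first inequality in \eqref{iso1}, applied to $f_i$, gives $|Z_i|\ge P_i/C$ for large $i$.

By Fubini's theorem, \eqref{tilt} and $|Z_i|\to\infty$, we can choose $p_i\in Z_i$ with $r(p_i)\to\infty$ and
$$
P(u_i;B(p_i,2\iota))\le C,\qquad\int_{B(p_i,2\iota)}\vartheta_i|\nabla u_i|\to0 .
$$
By Lemma \ref{local}(a), $u_i$ converges to a $c$-domain $\Omega$ in a ball of radius $3\iota/2$ in $\HH^n$. Its boundary is nonempty because $p_i\in Z_i$. By the Cauchy--Schwarz inequality, $\int|\nabla r\wedge\nabla u_i|\to0$ on this ball. So $\p_y\chi_\Omega=0$ in the coordinates of Section 2, and $\p\Omega$ consists of pieces of the horospheres $\{t=\mathrm{const}\}$. These have mean curvature $\pm(n-1)\ne c$, a contradiction.
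\end{proof}

From now on we assume, for contradiction, that
\begin{equation}\label{none}
M\text{ contains no nonempty bounded $c$-domain.}
\end{equation}
We say that points $x_1,\dots,x_k$ are a \emph{$\sigma$-fit} for $u$ if
$$
r(x_\mu)>\frac1\sigma,\qquad d(x_\mu,x_\nu)>2s_0-\sigma\ \ (\mu\ne\nu),\qquad\Big\|u-\sum_\mu\chi_{B(x_\mu,s_0)}\Big\|_1<\sigma .
$$
Let $\beta_k(u)$ be the infimum of those $\sigma$ for which $u$ has a $\sigma$-fit with $k$ points. This function is $1$-Lipschitz for the $L^1$ norm. For $a>0$, put $\beta^a=\beta_k$ if $a=k\omega$ with $k\in\mathbb N$, and $\beta^a=\infty$ otherwise.

\begin{lemm}\label{PS}
If $u_i$ is critical at level $a>0$, then $a=k\omega$ for some $k\in\mathbb N$, and $\beta_k(u_i)\to0$ along a subsequence.
\end{lemm}

\begin{proof}
By Lemmas \ref{bounded} and \ref{iso}, $P(u_i)$ and $\int u_i$ are bounded. In particular $\sup_{\Y}|\A'(u_i)Y|\to0$, so both parts of Lemma \ref{local} apply on all of $M_\infty$, for any sequence $p_i$. The limit is a $c$-domain of finite area and volume. It is bounded, by the monotonicity formula. If $M_\infty=M$, it is empty by \eqref{none}. If $M_\infty=\HH^n$, it is a union of disjoint balls of radius $s_0$ by \eqref{alex}.

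We extract these balls as in concentration compactness \cite{Li}. Let $k\ge0$ be the largest integer for which, along a subsequence, there are points $x_i^1,\dots,x_i^k$ tending to infinity with
$$
\liminf_{i\to\infty} d(x_i^\mu,x_i^\nu)\ge2s_0\ \ (\mu\ne\nu),\qquad\int_{B(x_i^\mu,s_0)}(1-u_i)\to0 .
$$
Let $B_i$ be the union of the balls $B(x_i^\mu,s_0)$, and let $w_i=u_i\chi_{M\setminus B_i}$. Then $\sup\bar w_i\to0$, since otherwise some limit would contain one more ball. As $P(w_i)$ is bounded and $Q(w_i)\to0$, \eqref{iso1} gives $\int w_i\to0$. Thus $\beta_k(u_i)\to0$ and $\int u_i\to k|B_{s_0}|$.

It remains to show that no area is lost. Let $\psi_i$ be cutoffs, bounded in $C^2$, which vanish within distance $1$ of $B_i$ and equal $1$ beyond distance $2$. By Lemma \ref{local}(b), the mass of $|Du_i|$ tends to zero on compact sets and on $\{\nabla\psi_i\ne0\}$, and it tends to $k|\p B_{s_0}|$ on the $2$-neighborhood of $B_i$. We have $\A'(u_i)(\psi_i\nabla r)\to0$, and the volume term in this expression tends to zero. By \eqref{hessr}, $G_{\nabla r}(\xi)\ge|\xi|/2$ outside a compact set. So the mass of $|Du_i|$ outside the $2$-neighborhood of $B_i$ tends to zero. Hence $a=k\omega$.
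\end{proof}

\begin{lemm}\label{deform}
Let $a>0$, $0<\sigma<1$ and $l\in\mathbb N$. There is $\eta_0>0$ such that for all $\eta\in(0,\eta_0]$ and $\delta>0$ there is $\delta'>0$ with the following property. If $X\subset\R^l$ is compact and $f:X\to W^{a+\eta}_{\delta'}$ is continuous, then there is a continuous map
$$
f':X\to W^{a-\eta}_\delta\cup\{\beta^a<\sigma\}
$$
such that $f'(x)=f(x)$ whenever $\A(f(x))\le a-3\eta$ or $\beta^a(f(x))\le\sigma/4$.
\end{lemm}

\begin{proof}
Take $m=3^l$, and take $r_*$ so small that $2^l|B(p,r_*)|<\sigma/4$ for all $p$. There is $\eps>0$ with the following property.
\begin{quote}
$(*)$ For each $\delta_1>0$ there is $\delta_2>0$ such that every $u\in\U$ with $|\A(u)-a|<\eps$, $\sl(u)<\eps$, $Q(u)<\delta_2$ and $\beta^a(u)\ge3\sigma/4$ is $(\eps,\delta_1)$-deformable in each annulus of some admissible family.
\end{quote}
Indeed, if $(*)$ fails for $\eps=1/i$, then it fails for some $\delta_1=\delta_i\le1/i$. Taking $\delta_2=\delta_i^4$, we obtain a critical sequence which contradicts Lemma \ref{PS}.

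\emph{Step 1. Tightening.} Choose a continuous $\psi:X\to[0,1]$ which equals $1$ where $f(x)$ satisfies
$$
\A\ge a-2\eta,\qquad\beta^a\ge\sigma/2,\qquad\sl\ge\eps/2,
$$
and which vanishes unless $\A>a-3\eta$, $\beta^a>\sigma/4$ and $\sl>\eps/3$. A finite partition of unity gives fields $Y_x\in\Y$, continuous in $x$, with
$$
\A'(f(x))Y_x<-\tfrac\eps4\big(1+P(f(x))\big)\qquad\text{on the support of }\psi.
$$
Let $f_1(x)$ be the result of flowing $f(x)$ by $Y_x$ for time $t_0\psi(x)$. The map $f_1$ is continuous, and $Q(f_1)\le C\delta'$.

We may assume $\eta\le1$. Then $P(f(x))\le C(a)$ where $\beta^a(f(x))<\sigma/2$. By \eqref{flow}, we can choose $t_0=t_0(\eps,\sigma,a)$ so that the following hold. The flow does not increase $\A$, and it lowers $\A$ by at least $\eps t_0/8$ where $\psi=1$. It changes $\sl$ by less than $\eps/2$. It maps those $f(x)$ with $\beta^a<\sigma/2$ into $\{\beta^a<3\sigma/4\}$. Put $\eta_0=\min\{1,\eps/3,\eps t_0/24\}$. Then $\sl(f_1)<\eps$ on the compact set
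$$
X_1=\{x\in X:\ \A(f_1(x))\ge a-2\eta,\ \beta^a(f_1(x))\ge3\sigma/4\}.
$$

\emph{Step 2. Deforming in annuli.} Let $\delta_1$ be small, depending on $\eta,\sigma,\delta,l$, and choose $\delta'$ with $C\delta'<\min\{\delta_1,\delta_2\}$. Divide $\R^l$ into equal closed cubes $q$, so small that $f_1$ oscillates by less than $\delta_1$ in $W^{1,1}$ on each doubled open cube $2q$. For each $q$ meeting $X_1$ choose $y_q\in q\cap X_1$, and let $(*)$ provide a list of $m$ annuli for $f_1(y_q)$. Call $q,q'$ neighbors if $2q\cap2q'\ne\emptyset$. A cube has fewer than $m$ neighbors other than itself.

We select one annulus $U_q$ from each list, so that neighbors receive disjoint annuli. Among the annuli remaining in the lists of the cubes not yet served, take one with the least outer radius $t'$, and assign it to its cube. Delete from the lists of the neighbors all annuli that meet it. Two remaining annuli in one list are more than $3t'$ apart, so each neighbor loses at most one. Repeating this, we never exhaust a list.

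Let $u_q^t$ be the path \eqref{path} for $f_1(y_q)$ in $U_q$. Let $\psi_q$ be a cutoff which equals $1$ on $q$ and is supported in $2q$. Put
$$
f'(x)=\mathcal T\Big(f_1(x)+\sum_q\big(u_q^{\psi_q(x)}-u_q^0\big)\Big),
$$
where $\mathcal T$ is truncation to $[0,1]$, which is continuous on $W^{1,1}$. For each $x$, at most $2^l$ terms are nonzero, and their annuli are disjoint. On such an annulus, $f'(x)=\mathcal T(u_q^{\psi_q(x)}+e)$ with $\|e\|_{W^{1,1}}<\delta_1$. Hence, with $C$ depending on $l$,
\begin{gather*}
Q(f'(x))\le C\delta_1,\qquad\|f'(x)-f_1(x)\|_1<\sigma/4,\\
\A(f'(x))\le\A(f_1(x))+C\delta_1-\eps\chi_{X_1}(x).
\end{gather*}
For small $\delta_1$, these inequalities show that $f'$ has the required range, both on $X_1$ and off it. A point with $\A(f(x))\le a-3\eta$ or $\beta^a(f(x))\le\sigma/4$ is not moved in Step 1. It lies in no $2q$ with $q$ meeting $X_1$, so it is not moved in Step 2.
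\end{proof}

\begin{coro}\label{between}
Let $k\ge0$ and $l\ge1$ be integers, $b<(k+1)\omega$, and $\eta,\delta>0$. There is $\delta'>0$ such that every continuous $f:X\to W^b_{\delta'}$, with $X\subset\R^l$ compact, can be replaced by a continuous $f':X\to W_\delta^{k\omega+\eta}$ which agrees with $f$ where $\A(f)\le k\omega+\eta/2$.
\end{coro}

\begin{proof}
For $a\in[k\omega+\eta,b]$ we have $\beta^a=\infty$. Cover this interval by finitely many intervals $(a-\eta_a,a+\eta_a)$, where $\eta_a<\eta/6$ is allowed by Lemma \ref{deform}. Apply that lemma successively from the top down.
\end{proof}

\begin{coro}\label{pass}
For $b<\omega$ there is $\delta_0>0$ such that no path in $W^b_{\delta_0}$ joins $0$ to a function with $\A<-\omega/2$.
\end{coro}

\begin{proof}
Such a path contains a function with $\int u=v$, for any given $0<v<\omega/2c$. Then $\bar u\le Cv$, and \eqref{iso1} gives $v\le Cv^{1/n}P(u)+CQ(u)$. So there are $v,\eta,\delta>0$ for which $\int u=v$ and $Q(u)<\delta$ imply $\A(u)\ge\eta$. Corollary \ref{between} with $k=0$ would move the path into $W^\eta_\delta$ without moving its ends, which is impossible.
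\end{proof}

We turn to the test families. They contain arbitrarily many balls, so the error for each ball must be computed to second order. Fix a small $\kappa_0\in(0,s_0/10)$ with $\alpha(s_0+\kappa_0)>0$.

\begin{lemm}\label{ball}
Let $r(p)$ be large, $|s-s_0|\le\kappa_0$ and $B=B(p,s)$. Put $\eps_1=\sup_B|\mathcal E|$ and $\eps_2=\sup_B|\mathcal R|$. Then
$$
\A(B)\le\omega+C\int_B\mathcal S^-+C\eps_1\eps_2 .
$$
\end{lemm}

\begin{proof}
Note that $\eps_1\le C\eps_2$. In polar coordinates $(t,\xi)$ at $p$, write the volume form as $y^{n-1}dt\,d\xi$, and put $e=\mathcal E(\p_t,\p_t)$. The Riccati equation gives $y''\le(1-\frac e{n-1})y$. Let $z$ solve the corresponding equation with $z(0)=0$, $z'(0)=1$. Then $y/z\le1$ is nonincreasing, and
$$
y^{n-1}(s)-c\int_0^sy^{n-1}\,dt\le z^{n-1}(s)-c\int_0^sz^{n-1}\,dt,
$$
because the right side is positive when $\eps_1$ is small. We expand $z$ to first order in $e$ and integrate over $\xi$. Denote integrals over $\xi$ by a tilde, and abbreviate $\mathrm{sh}=\sinh$, $\mathrm{ch}=\cosh$. We obtain
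\begin{equation}\label{exp}
\A(B)\le\alpha(s)+(n-1)\big(\mathrm{sh}^{n-2}(s)\phi(s)-cI(s)\big)+C\eps_1^2,
\end{equation}
where $\phi''-\phi=-\frac{\tilde e\,\mathrm{sh}}{n-1}$, $\phi(0)=\phi'(0)=0$, and $I(s)=\int_0^s\mathrm{sh}^{n-2}\phi\,dt$.

The tensor $\mathcal E-\frac12\mathcal Sg$ is divergence free, with trace $-\frac{n-2}2\mathcal S$. Pair it with $\nabla^2\mathrm{ch}\,t=\mathrm{ch}\,t\cdot g+O(\eps_2)$ and integrate over $B(p,t)$. As $y=\mathrm{sh}\,t\,(1+O(\eps_2))$, this gives
$$
\mathrm{sh}^n\big(\tilde e-\tfrac12\tilde{\mathcal S}\big)=-\tfrac{n-2}2\,\mathfrak m+O(\eps_1\eps_2t^n),\qquad
\mathfrak m(t)=\int_0^t\mathrm{ch}\,\mathrm{sh}^{n-1}\tilde{\mathcal S}.
$$
Equivalently, $(\mathrm{sh}^{2-n}\mathfrak m)'=2\,\mathrm{sh}\,\mathrm{ch}\,\tilde e+O(\eps_1\eps_2)$. The function $w=\mathrm{sh}\,\phi-\mathrm{ch}\,\phi'$ satisfies $(n-1)w'=\mathrm{sh}\,\mathrm{ch}\,\tilde e$. Hence
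$$
2(n-1)\,\mathrm{sh}^{n-2}w=\mathfrak m+O(\eps_1\eps_2)\ge-C\int_B\mathcal S^--C\eps_1\eps_2 .
$$
Since $\big(\mathrm{sh}^{n-1}\phi/\mathrm{ch}-(n-1)I\big)'=-\mathrm{sh}^{n-1}w/\mathrm{ch}^2$, it follows that
$$
\mathrm{sh}^{n-2}(s)\phi(s)-(n-1)\coth(s)\,I(s)\le C\int_B\mathcal S^-+C\eps_1\eps_2 .
$$
Replacing $(n-1)\coth s$ by $c$ costs at most $C\eps_1|s-s_0|$. As $\alpha(s)\le\omega-(s-s_0)^2/C$, this cost is absorbed in \eqref{exp} up to $C\eps_1^2$.
\end{proof}

Now let $\Gamma$ be as in Theorem \ref{general}. Consider balls $B_1,\dots,B_k$ with centers on $\Gamma\times\{\rho\}$ and radii in $[0,s_1]$, and let $0<\kappa\le\kappa_0$. Going through them in order, call a ball \emph{good} if its radius is within $\kappa$ of $s_0$ and its center has distance at least $2s_0-3\kappa$ from the centers of all earlier good balls. Otherwise call it \emph{bad}. The centers of good balls are $s_0$-separated. So these balls have bounded overlap, and there are at most $Ce^{j\rho}$ of them.

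\begin{lemm}\label{union}
There are $\gamma(\kappa)>0$, $\rho(\kappa)$, and a function $\mathfrak e(\rho)\to0$, all independent of $k$, such that for $\rho\ge\rho(\kappa)$,
$$
\A(B_1\cup\dots\cup B_k)\le k\omega+\mathfrak e(\rho)-\gamma(\kappa)\,\#\{\text{\rm bad balls}\}.
$$
If one of the radii equals $s_1$, then $\A(B_1\cup\dots\cup B_k)\le(k-4)\omega+\mathfrak e(\rho)$.
\end{lemm}

\begin{proof}
Add the balls one at a time. Let $B$, of radius $s$, be added to the union $E$ of the earlier ones. By the submodularity of perimeter,
$$
\A(E\cup B)-\A(E)\le\A(B)-\A(E\cap B).
$$
Identify $B$ with a hyperbolic ball, and let $t\le s$ be the radius of the hyperbolic ball with the same hyperbolic volume as $E\cap B$. The isoperimetric inequality in $\HH^n$ gives, as $\rho\to\infty$,
$$
\A(E\cap B)\ge\alpha(t)-o(1)\,t^{n-1},\qquad\A(B)=\alpha(s)+o(1).
$$

If $B$ is good, then $\A(E\cap B)\ge0$, and the increment is bounded by Lemma \ref{ball}. If $|s-s_0|>\kappa$, then $\alpha(t)\ge\min\{0,\alpha(s)\}$, so the increment is at most $\max\{\alpha(s),0\}+o(1)\le\omega-\gamma(\kappa)$. If $B$ is bad and $|s-s_0|\le\kappa$, then $E\cap B$ contains a ball of radius $\kappa/2$. So $\alpha(t)$ has a positive lower bound, and the increment is again at most $\omega-\gamma(\kappa)$.

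The errors from the good balls sum to at most a constant times the expression in \eqref{falloff}, with $\ell=s_1$. This defines $\mathfrak e(\rho)$. For the last assertion, put a ball of radius $s_1$ first. It contributes $-4\omega+o(1)\le-3\omega$.
\end{proof}

Because balls cannot leave the end, the topology of $N$ gives a cohomology class on functions that are close to $k$ balls. Choose $\lambda\in H^j(N)$ with $\langle\lambda,[\Gamma]\rangle=1$. Let $\mathcal C_k$ be the space of subsets of $N\times(r_0,\infty)$ with $k$ elements. The pairs $(x,S)$ with $x\in S\in\mathcal C_k$ form a $k$-sheeted covering of $\mathcal C_k$, which maps to $N$ by projecting $x$. Let $\lambda_k\in H^j(\mathcal C_k)$ be the transfer of the pullback of $\lambda$. Put $\iota'=\min\{\iota,s_0/10\}$.

\begin{lemm}\label{centers}
Let $k\ge1$, and let $\sigma$ be small depending on $k$. There is a continuous map $\pi:\{\beta_k<\sigma\}\to\mathcal C_k$ such that $\pi(u)$ lies pointwise within $\iota'$ of every $\sigma$-fit for $u$.
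\end{lemm}

\begin{proof}
A union of disjoint balls of radius $s_0$ in $\HH^n$ determines their centers. Taking limits, we see that for small $\sigma$ any two $\sigma$-fits for the same $u$ agree within $\iota'$, under a unique matching. These matchings are compatible, since the points of a fit are more than $10\iota'$ apart. For each configuration, the functions for which it is a $\sigma$-fit form an open set. Take a partition of unity subordinate to this cover, and average matched points by the Riemannian center of mass.
\end{proof}

We are ready to prove the two theorems.

\begin{proof}[Proof of Theorem \ref{main} and Theorem \ref{general}]
Theorem \ref{main} follows from Theorem \ref{general}. In cases (i) and (ii), take for $\Gamma$ a component of $N$. In case (iii), take an embedded circle that is nonzero in $H_1(N)$. To prove Theorem \ref{general}, we derive a contradiction from \eqref{none}.

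\emph{Step 1. The families.} Let $C\Gamma$ be the cone $\Gamma\times[0,s_1]/\Gamma\times\{0\}$, and let $X_k$ be its $k$-th symmetric product. A point of $X_k$ is an unordered $k$-tuple $z=\{(\xi_\mu,s_\mu')\}$. Let $\p X_k$ be the subset where some $s'_\mu=s_1$. The space $X_0$ is a point, and $\p X_0=\emptyset$. The pair $(X_k,\p X_k)$ is a polyhedral pair of dimension $q_k=k(j+1)$. Away from $\p X_k$, it is a manifold except where two entries coincide or one is the vertex. That set has codimension $j+1\ge2$. So there is a fundamental class $[X_k]\in H_{q_k}(X_k,\p X_k)$. The sets
$$
\Omega_\rho(z)=\bigcup_\mu B\big((\xi_\mu,\rho),s'_\mu\big)
$$
depend continuously in $L^1$ on $(z,\rho)$, and have perimeter at most $Ck$.

\emph{Step 2. The constants.} Choose $\rho_0\ge\rho(\kappa_0)$ with $\mathfrak e(\rho)<\omega/4$ for all $\rho\ge\rho_0$. On $\Gamma\times\{\rho_0\}$ the number of good balls is bounded. So by Lemma \ref{union} there is $K\ge1$ with
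\begin{equation}\label{crowd}
\A(\Omega_{\rho_0}(z))\le(K-1)\omega\qquad\text{for all }z\in X_K .
\end{equation}
Put $l=2q_K+3$, and choose $\sigma$ so that Lemma \ref{centers} holds for $1\le k\le K$.

Let $Z_k\subset X_k$ be the compact set of those $z$ for which all the balls of $\Omega_\rho(z)$ are good with respect to $\kappa$. Let $V_k\supset Z_k$ be the open set where the radii differ from $s_0$ by less than $2\kappa$ and the centers are more than $2s_0-4\kappa$ apart. Fix $\kappa$ so small that $V_k$ lies in the manifold part of $X_k\setminus\p X_k$ and that, for large $\rho$, the centers are a $\sigma/8$-fit for $\Omega_\rho(z)$ whenever $z\in V_k$ and $k\le K$.

Choose $\eta<\frac18\min\{\omega,\gamma(\kappa)\}$ allowed by Lemma \ref{deform} at each of the levels $\omega,2\omega,\dots,K\omega$. Then fix $\rho\ge\max\{\rho_0,\rho(\kappa)\}$ large, with $\mathfrak e(\rho)<\eta/4$.

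Let $\delta_0$ be given by Corollary \ref{pass} for $b=\omega-\eta$. Given $\delta_{k-1}$, apply Lemma \ref{deform} with $a=k\omega$ and $\delta=\delta_{k-1}$. Feed the resulting $\delta'$ into Corollary \ref{between}, with $b=(k+1)\omega-\eta$, to obtain $\delta_k\le\delta_{k-1}$.

Finally, let $F_k:X_k\to\U$ be the smoothing of $\Omega_\rho$, with one small parameter for all $k\le K$. By Lemma \ref{union} we may arrange that $Q(F_k)<\delta_K$, that the centers are a $\sigma/4$-fit for $F_k(z)$ when $z\in V_k$, and that
\begin{equation}\label{bounds}
\A(F_k)\le
\begin{cases}
k\omega+\eta/2&\text{on }X_k,\\
k\omega-3\eta&\text{on }X_k\setminus Z_k,\\
(k-3)\omega&\text{on }\p X_k .
\end{cases}
\end{equation}
Consider the statement
$$
(\mathrm H_k)\qquad\qquad F_{k*}[X_k]=0\quad\text{in }H_{q_k}\big(W_{\delta_k}^{(k+1)\omega-\eta},\,W_{\delta_k}^{(k-\frac12)\omega}\big).
$$
Corollary \ref{pass} says that $(\mathrm H_0)$ is false. On the other hand, $(\mathrm H_K)$ is true. To see this, move the centers from $\Gamma\times\{\rho\}$ to $\Gamma\times\{\rho_0\}$. By Lemma \ref{union} with $\kappa_0$, and for a small smoothing parameter, this is a homotopy of maps into the pair in $(\mathrm H_K)$. By \eqref{crowd} it ends in the smaller space. So it remains to show that $(\mathrm H_k)$ implies $(\mathrm H_{k-1})$ for $1\le k\le K$.

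\emph{Step 3. Localization.} Assume $(\mathrm H_k)$, and put
$$
L=W_{\delta_{k-1}}^{k\omega-\eta},\qquad L'=W_{\delta_{k-1}}^{(k-\frac32)\omega},\qquad\N=\{u\in\U:\beta_k(u)<\sigma\}.
$$
The chain $F_k(X_k)$ equals $\p y+w$, where $y$ is a singular chain in the larger space of $(\mathrm H_k)$ and $w$ is one in the smaller space. The simplices of these chains form a finite complex of dimension at most $q_k+1$. It embeds in $\R^l$ and carries a continuous map to $W_{\delta_k}^{(k+1)\omega-\eta}$. Apply Corollary \ref{between} and then Lemma \ref{deform} to this map. By \eqref{bounds} and the fit on $V_k$, the chains $F_k(X_k)$ and $w$ are not moved, while $y$ is replaced by a chain in $L\cup\N$. Therefore
\begin{equation}\label{zero}
F_{k*}[X_k]=0\quad\text{in }H_{q_k}(L\cup\N,L).
\end{equation}

\emph{Step 4. Removing one ball.} The sets $L$ and $\N$ are open, so excision identifies $H_*(L\cup\N,L)$ with $H_*(\N,\N\cap L)$. We can thus take the cap product with $\pi^*\lambda_k\in H^j(\N)$. Let $\Theta$ be the composition
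$$
H_{q_k}(L\cup\N,L)\xrightarrow{\ \cap\,\pi^*\lambda_k\ }H_{q_k-j}(L\cup\N,L)\xrightarrow{\ \p\ }H_{q_{k-1}}(L,L').
$$
We claim that $\Theta(F_{k*}[X_k])=F_{k-1*}[X_{k-1}]$.

The map $F_k$ sends $V_k$ into $\N$ and $X_k\setminus Z_k$ into $L$. So $F_{k*}[X_k]$ is the image of the fundamental class of the manifold $V_k$ along $Z_k$, in $H_{q_k}(V_k,V_k\setminus Z_k)$. By Lemma \ref{centers}, $\pi\circ F_k$ is homotopic on $V_k$, along short geodesics, to the map that records the centers. The restriction of $\lambda$ to $\Gamma$ is Poincar\'e dual to a point $\xi_0\in\Gamma$. Under Poincar\'e duality the transfer corresponds to pushing forward locally finite cycles. Hence $F_k^*\pi^*\lambda_k$ is dual in $V_k$ to the closed submanifold on which some $\xi_\mu$ equals $\xi_0$. The $\xi_\mu$ are distinct on $V_k$, so this submanifold is parametrized bijectively by the relevant part of
$$
\Psi:[0,s_1]\times X_{k-1}\to X_k,\qquad\Psi(s,z)=z\cup\{(\xi_0,s)\}.
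$$
The map $\Psi$ sends the boundary of $[0,s_1]\times X_{k-1}$ into $X_k\setminus Z_k$. It follows that
$$
F_{k*}[X_k]\cap\pi^*\lambda_k=(F_k\circ\Psi)_*\big[[0,s_1]\times X_{k-1}\big].
$$
The boundary of the product has three parts. The parts $\{s_1\}\times X_{k-1}$ and $[0,s_1]\times\p X_{k-1}$ are sent by $\Psi$ into $\p X_k$, and then by $F_k$ into $L'$, according to \eqref{bounds}. On $\{0\}\times X_{k-1}$ we have $F_k\circ\Psi=F_{k-1}$. This proves the claim.

By the claim and \eqref{zero}, $F_{k-1*}[X_{k-1}]=0$ in $H_{q_{k-1}}(L,L')$, which is $(\mathrm H_{k-1})$. Descending from $k=K$ we reach $(\mathrm H_0)$, a contradiction. So \eqref{none} is false, and the proof is complete.
\end{proof}

\end{document}
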